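# A Variance-Reduced Decoupling Method for Hamiltonian Simulation with Near-Optimal Dependence on the Number of Terms

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the problem of implementing $e^{-iHt}$ on a quantum computer, where $H$ is a sum of $m$ terms whose norms add up to at most $\lambda$. Methods that use every term in every step need about $m\lambda t$ operations. Methods that sample one term per step need about $\lambda^2t^2/\varepsilon$ for error $\varepsilon$. We show that this trade-off can be avoided: $\tilde O(m+\sqrt m\,\lambda t)$ single-term exponentials and elementary gates suffice, with polylogarithmic dependence on $1/\varepsilon$ and polylogarithmically many ancillas. We assume no locality or commutation, and the bound does not depend on the dimension. The method adapts the stochastic decoupling idea of Mishchenko and Richtárik from convex optimization: expensive parts of the sum are represented by memory vectors, each refreshed at its own rate through its own resolvent. We also prove a lower bound. Together, the results determine the worst-case number of single-term exponentials, up to logarithmic factors, as $\min\{m+\sqrt m\,\lambda t,\ \lambda^2t^2/\varepsilon\}$ for $m\ge2$ and $\lambda t\ge1$. For unequal norms, the cost per unit of time is governed by their $\ell_{2/3}$ quasi-norm.

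## 1 Introduction

The subject of this paper is the simulation problem

$$\psi\mapsto e^{-iHt}\psi,\qquad H=\sum_{j=1}^m H_j,\qquad \|H_j\|\le\lambda_j. \tag{1}$$

Here $H_1,\dots,H_m$ are time-independent Hermitian matrices, and the bounds $\lambda_1\ge\dots\ge\lambda_m>0$ are known. We write $\lambda=\sum_j\lambda_j$. Each $e^{-i\theta H_j}$ is assumed easy to apply, and the difficulty is that $m$ is large.

General-purpose algorithms for (1) fall into two families. Product formulas [8], Taylor series methods [4] and qubitization [18] are linear or almost linear in $\lambda t$. Each of their steps goes through all the terms, so the cost is about $m\lambda t$. The randomized compiler qDRIFT [5] applies one random term per step and has no dependence on $m$. Its sampling noise raises the number of steps to $\lambda^2t^2/\varepsilon$.

Several works interpolate between the two families [14, 24]. For terms of equal norm, however, every general bound known to us is at least of order $\min\{m\lambda t,\lambda^2t^2\}$. This leaves a basic question: *can the cost be linear in $\lambda t$ with a coefficient that is polynomially smaller than $m$, and what is the best coefficient?*

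**Applications.** Problem (1) is the standard form of simulation in quantum chemistry and many-body physics, where $H_j$ is a multiple of a Pauli string. It is also the main cost in phase estimation. Appendix A gives the resulting gate counts.

**Variance reduction.** Finite-sum optimization once faced the same choice between full passes and noisy single-term steps. Variance reduction resolved it, and the optimal dependence on the number of terms is $\sqrt m$ [26]. The Stochastic Decoupling Method (SDM) of Mishchenko and Richtárik [22], which extends Point-SAGA [11], reduces variance using only proximal steps on single terms. The proximal step for $iH_j$ is the resolvent $(I+i\eta H_j)^{-1}$, whose reflection is unitary. This makes SDM a natural starting point for a quantum algorithm.

## 2 Summary of Contributions

SDM keeps one memory vector per term. Its main step sees only the average of these vectors, and each vector is refreshed by the proximal operator of its own term. Firm non-expansiveness then controls a Lyapunov function that adds the squared errors of the iterate and of the memory. We build a version in which such a sum of squares is the squared norm of a quantum state. The whole memory then fits into a small index register.

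To state the results, define

$$\Lambda_\kappa=\Big(\sum_{j\le\kappa}\lambda_j^{2/3}\Big)^{3/2},\qquad \Lambda=\Lambda_m,\qquad \mu_\kappa=\sum_{j>\kappa}\lambda_j,$$

$$\Gamma=\min_{1\le\kappa\le m}\Big\{\kappa+\Lambda_\kappa t+\frac{\mu_\kappa^2t^2}{\varepsilon}\Big\}. \tag{2}$$

Hölder's inequality gives $\Lambda\le\sqrt m\,\lambda$.

**Square-root dependence on the number of terms.** We solve (1) with $\tilde O(m+\Lambda t)$ single-term exponentials and other gates (Theorem 3). For example, if the norms are equal, $\lambda t=m$ and $\varepsilon$ is constant, the cost falls from $m^2$ to $\tilde O(m^{3/2})$.

**Compatibility with sampling.** Sampling the small terms reduces the cost to $\tilde O(\Gamma)$ (Corollary 1).

**Optimality.** Every algorithm that accesses the terms one at a time needs $\tilde\Omega(\Gamma)$ exponentials (Theorem 4). This holds for all $t$, all $\varepsilon\le1/3$, and all norm profiles with $\lambda_1\le2\lambda_2$.

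*Table 1. Worst-case cost for $\lambda t\ge1$, up to logarithmic factors, counting an operation on one term as one unit.*

| Method | Cost | Source |
|---|---|---|
| Product formula of fixed order $p$ | $m(\lambda t)^{1+1/p}\varepsilon^{-1/p}$ | [8] |
| Taylor series, qubitization | $m\lambda t$ | [4, 18] |
| qDRIFT | $\lambda^2t^2/\varepsilon$ | [5] |
| Decoupling | $m+\Lambda t\le m+\sqrt m\,\lambda t$ | Theorem 3 |
| Decoupling with sampling | $\Gamma$ | Corollary 1 |
| Lower bound | $\Gamma$ | Theorem 4 |

**Related work.** Randomly ordered product formulas [7] improve the dependence on accuracy but keep the factor $m\lambda t$. Randomized phase estimation [25] removes $m$ but is quadratic in $\lambda t$. Data-lookup circuits [19] save a square root in non-Clifford gates, while their total gate count remains linear in the size of the data. Commutator bounds [8] can be better than ours for structured Hamiltonians.

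Several of our tools come from elsewhere.

- Paying for each summand in proportion to its norm is the aim of interaction-picture simulation [17, 21]. Its overhead grows exponentially with the number of nested summands.
- The transducers of Belovs, Jeffery and Yolcu [1] use stationary auxiliary vectors, inputs spread over many time slots, and batched oracle calls. Our circuit is of this type. We also recall a transducer for the Cayley transform from recent work on time-dependent simulation, for which we lack a precise reference, and we claim no novelty for that building block. Its classical counterpart is a wave digital filter [12].
- Our decomposition of $H$ is a multilevel control variate [13].
- Linear combinations of product formulas appear in [9, 20], and martingale analyses of random products appear in [6].
- The lower bound combines the weighted path of [3], the hybrid argument of [2], and hidden random directions as in [26].

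## 3 Preliminaries

**Queries and error.** A *query* applies a controlled $e^{-i\theta H_j}$, where the index $j$ and the angle $\theta$ are classical. Between queries, an algorithm may use randomness and any quantum operations independent of the terms, including measurements. Keeping $j$ classical makes the cost of visiting many terms visible: an oracle that selects $j$ in superposition normally hides $m$ operations.

An algorithm has *error* $\varepsilon$ if its output is within trace distance $\varepsilon$ of the correct one for every input, including inputs entangled with a reference system. Let $Q^*$ be the least number of queries that achieves error $\varepsilon$ for all terms obeying (1), in every dimension. Throughout, $t>0$ and $0<\varepsilon\le1/3$. A *gate* is a one- or two-qubit unitary.

**Block encodings.** Let $J\psi=|0\rangle\otimes\psi$ append $a$ ancilla qubits. The decoupling step needs only the following description of a Hamiltonian.

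**Assumption 1.** We have $G=\sum_{\ell=1}^L\alpha_\ell J^\dagger O_\ell J$, where $\alpha_\ell>0$ and each $O_\ell$ is a Hermitian unitary that can be applied with a control.

We write $\alpha=\sum_\ell\alpha_\ell$, so that $\|G\|\le\alpha$. Standard facts used in the proofs are collected in Appendix C.

## 4 The Algorithm

We first describe a recursion on vectors. Fix a stepsize $0<\eta\le1/(4\alpha)$ and unitaries $R_1,\dots,R_K$ with $K\ge8L$. The recursion computes $U\psi$, where

$$U=R_KW\cdots R_1W,\qquad W=(I-i\eta G)(I+i\eta G)^{-1}.$$

Suitable single-qubit gates $R_s$ will later turn this into $e^{-iGt}\psi$. Set

$$p_\ell=\eta\alpha_\ell,\qquad \beta=\sum_\ell p_\ell,\qquad n_\ell=\min\{K,\lfloor1/p_\ell\rfloor\}.$$

> **Algorithm 1: Decoupled iteration**
>
> **Initialize** $w_1^k=\psi$ for all $k\ge0$, $w_s^0=0$ for $s>1$, and $y_{s,\ell}^k=0$ for $0\le k<n_\ell$.
>
> **For** $k=0,1,\dots$, and for all stages $s\le K$ and all $\ell\le L$:
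>
> 1. $x_s^k=\big(w_s^k+\sum_\ell\sqrt{p_\ell}\,J^\dagger y_{s,\ell}^k\big)/(1+\beta)$
> 2. $w_{s+1}^{k+1}=R_s(2x_s^k-w_s^k)$
> 3. $v_{s,\ell}^k=2\sqrt{p_\ell}\,Jx_s^k-y_{s,\ell}^k$
> 4. $y_{s,\ell}^{k+n_\ell}=\tfrac12\big(y_{s,\ell}^k-iO_\ell v_{s,\ell}^k\big)$

As in SDM, the main step (line 1) sees the summands only through their memory vectors. Line 4 is a proximal step on one summand. Indeed, $(I+iO_\ell)^{-1}=\frac12(I-iO_\ell)$, so the line reads

$$y^+=y-\sqrt{p_\ell}\,Jx+(I+iO_\ell)^{-1}\big(2\sqrt{p_\ell}\,Jx-y\big).$$

Its result is needed only $n_\ell$ iterations later. A quantum computer can therefore perform $n_\ell$ such updates, for all stages, with one call to $O_\ell$. Each summand is called at a rate proportional to $\alpha_\ell$, which mirrors importance sampling in SDM.

The map $(w,y_\ell)\mapsto(2x-w,v_\ell)$ is a reflection, and $2\|y_\ell^+\|^2\le\|y_\ell\|^2+\|v_\ell\|^2$. Hence

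$$\|w^+\|^2+2\sum_\ell\|y_\ell^+\|^2\le\|w\|^2+2\sum_\ell\|y_\ell\|^2. \tag{3}$$

This is our counterpart of the key lemma of [22]. It holds in every step, with no expectation, which allows the vectors to be stored as amplitudes.

## 5 Hamiltonian Estimators

Algorithm 1 is efficient when there are few summands and the expensive ones are small. We obtain such a decomposition by repeatedly discarding half of the terms at random and doubling the others. The difference between two successive samples is a control variate.

Let $\theta_\ell=2^{\ell-1}\Lambda m^{-3/2}$, and let $\ell_j$ be the least $\ell\ge1$ with $\theta_\ell\ge\lambda_j$.

> **Algorithm 2: Random decomposition**
>
> Start with $\Delta_\ell=0$ for all $\ell$. Independently for each $j$, and for $k=0,1,\dots$:
>
> 1. Draw a uniform sign $\sigma$ and add the term $\sigma2^kH_j$ to $\Delta_{\ell_j+k}$.
> 2. If $\sigma=+1$, stop processing $j$.

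Let $m_\ell$ be the number of terms in $\Delta_\ell$. Each has norm at most $\theta_\ell$. Given the signs at lower levels, the set of terms at level $\ell$ is fixed, and their signs are independent and uniform.

**Lemma 1** (Proof in Appendix D.1). *Almost surely $H=\sum_\ell\Delta_\ell$. With probability at least $1/2$, the following event $\mathcal E$ holds:*

$$\sum_\ell m_\ell\le12m,\qquad \sum_\ell m_\ell^{3/2}\theta_\ell\le900\Lambda,\qquad m_\ell=0\ \text{ for }\ \ell>L_0:=5+\tfrac52\log_2m.$$

The usual block encoding of $\Delta_\ell$ has normalization $m_\ell\theta_\ell$, which would give no gain. The random signs allow a normalization close to $\sqrt{m_\ell}\,\theta_\ell$ at almost the same cost.

**Lemma 2** (Proof in Appendix D.2). *Let $\Delta=\sum_{j=1}^n\sigma_jB_j$, where the $B_j$ are Hermitian, $\|B_j\|\le\theta$, and the signs are independent and uniform. For every integer $q\ge1$ there are a number $\gamma_q=O(\sqrt q\log 2q)$ and a Hermitian unitary $O$, depending on the signs, such that with $\alpha_\Delta=\gamma_q\theta\sqrt n$,*

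$$\big(\mathbb E\|(\alpha_\Delta J^\dagger OJ-\Delta)\phi\|^2\big)^{1/2}\le4^{-q}\alpha_\Delta\quad\text{for every fixed unit vector }\phi.$$

*Here $a=O(\log 2q)$. A controlled $O$ uses $O(n\log 2q)$ controlled exponentials of the $B_j$ and $n\cdot\mathrm{poly}(q)$ gates.*

The guarantee is for a fixed vector, and this keeps it independent of the dimension. We will apply it only along the exact trajectory $e^{-iHs}\psi$, which does not depend on the signs.

## 6 Convergence

### 6.1 Linear convergence of the decoupled iteration

**Theorem 1** (Proof in Appendix D.3). *Under Assumption 1, Algorithm 1 satisfies*

$$\|w_{K+1}^k-U\psi\|\le8K\,e^{13L-k/(8K)}\|\psi\|.$$

The next lemma turns the recursion into a circuit.

**Lemma 3** (Proof in Appendix D.4). *Suppose that the $R_s$ are single-qubit gates repeating with period $\pi_0$, and let $0<\delta\le1$. For some $N=O(K(L+\log(K/\delta)))$, there is a circuit $\mathcal U$ with*

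$$\|\mathcal U|0\rangle\psi-|0\rangle U\psi\|\le\sqrt{10\delta}\,\|\psi\|.$$

*It calls each $O_\ell$ at most $12N/n_\ell$ times. It uses $N\cdot\mathrm{poly}(L,a,\pi_0,\log N)$ gates and $\mathrm{poly}(L,a,\pi_0,\log N)$ ancillas.*

**Theorem 2** (Proof in Appendix D.5). *Under Assumption 1, let $\Xi=L+\log((2+\alpha t)/\varepsilon)$. There is a circuit with $\|\mathcal U|0\rangle\psi-|0\rangle e^{-iGt}\psi\|\le\varepsilon\|\psi\|$ that calls each $O_\ell$ at most*

$$O(\Xi+\Xi^2\alpha_\ell t)$$

*times. It uses $(1+\alpha t)\,\mathrm{poly}(\Xi,a)$ gates and $\mathrm{poly}(\Xi,a)$ ancillas.*

### 6.2 Cost $\tilde O(m+\Lambda t)$ for a general Hamiltonian

Level $\ell$ costs about $m_\ell$ queries per call, and it is called about $1+\sqrt{m_\ell}\,\theta_\ell t$ times. Lemma 1 bounds the sum of these products, which gives our main result.

**Theorem 3** (Proof in Appendix D.6). *Let $\mathcal L=\log((2+m+\Lambda t)/\varepsilon)$. There is a random circuit $\mathcal U$, whose distribution depends only on $(\lambda_j)$, $t$ and $\varepsilon$, such that*

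$$\mathbb E\,\|\mathcal U|0\rangle\psi-|0\rangle e^{-iHt}\psi\|^2\le\varepsilon^2\quad\text{for every unit vector }\psi.$$

*In particular, it has error $\varepsilon$. Every realization uses*

$$O(m\mathcal L^2+\Lambda t\,\mathcal L^3)$$

*queries, $(m+\Lambda t)\,\mathrm{poly}(\mathcal L)$ gates and $\mathrm{poly}(\mathcal L)$ ancillas.*

**Corollary 1** (Proof in Appendix D.7). *Error $\varepsilon$ is achievable with $O(\Gamma\log^3(\Gamma/\varepsilon))$ queries and $\Gamma\,\mathrm{polylog}(\Gamma/\varepsilon)$ gates.*

### 6.3 A matching lower bound

**Theorem 4** (Proof in Appendix D.8). *Let $m\ge2$ and $\lambda_1\le2\lambda_2$. For an absolute constant $C$,*

$$\Gamma\le C(Q^*+1)\log^{3/2}(Q^*+2).$$

Some condition on $\lambda_1$ is needed, because a lone term can be evolved for any time with one query.

**Corollary 2.** *For $m\ge2$ and $\lambda t\ge1$, the worst case of $Q^*+1$ over profiles with sum $\lambda$ is*

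$$\tilde\Theta\big(\min\{m+\sqrt m\,\lambda t,\ \lambda^2t^2/\varepsilon\}\big).$$

For the upper bound, take $\kappa=m$ or $\kappa=1$ in (2). For the lower bound, take $\lambda_j=\lambda/m$ and distinguish $\kappa\ge m/2$ from $\kappa<m/2$.

## 7 Implementation Details

**Compiling the circuit.** Run Algorithm 2 until $\mathcal E$ holds, which takes at most two attempts on average. Encode each non-empty level by Lemma 2, and insert these encodings into Theorem 2. All indices and angles are then fixed. No quantum random-access memory or intermediate measurement is needed.

**Scope.** We have not optimized constants or logarithms, and we report no experiments. The savings rely on reusing the same terms throughout the evolution, so we make no claim for time-dependent Hamiltonians. Theorem 4 concerns black-box terms and is not a circuit lower bound for explicitly given Pauli Hamiltonians.

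# Supplementary Material

## A Applications

**Pauli Hamiltonians.** Let $H=\sum_jh_jP_j$, where each Pauli string acts on at most $n$ qubits. A query costs $O(n)$ gates. Theorem 3 therefore gives a total gate count, Clifford gates included, of

$$\tilde O\Big(nm+nt\big(\textstyle\sum_j|h_j|^{2/3}\big)^{3/2}\Big).$$

**Phase estimation.** Given an eigenstate, the algorithm of [10] estimates its energy to accuracy $\delta\le\lambda/2$ with probability at least $3/4$. It uses $O(\log(\lambda/\delta))$ controlled evolutions of total time $O(1/\delta)$. Applying Theorem 3 to the terms $|1\rangle\langle1|\otimes H_j$ gives success probability $2/3$ with $\tilde O(m+\Lambda/\delta)$ queries. The bounds from [18, 25] are $\tilde O(m\lambda/\delta)$ and $\tilde O(\lambda^2/\delta^2)$.

## B Relation to Existing Methods

SDM cannot be run unchanged on amplitudes. For a skew-Hermitian term, firm non-expansiveness is an equality, and the SDM update satisfies

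$$\|x^+\|^2+\|\eta y_j^+\|^2=\|z+\eta y_j\|^2.$$

The map $(z,\eta y_j)\mapsto(x^+,\eta y_j^+)$ thus has norm $\sqrt2$. The analysis in [22] removes the cross term only in expectation.

We therefore separate randomness from memory. Random cross terms cancel inside Lemma 2. Memory is attached to the $O(\log m)$ levels and follows a fixed schedule. With unit delays, each stage of Algorithm 1 is a Douglas–Rachford iteration [16], a scheme that SDM also contains as a special case.

## C Basic Facts

**Fact 1** (Duhamel). For Hermitian $G$ and $H$,

$$e^{-iGt}-e^{-iHt}=-i\int_0^te^{-iG(t-s)}(G-H)e^{-iHs}\,ds.$$

**Fact 2** (Central differences, see [15]). For $0<|r|\le q$, let

$$c_r=\frac{(-1)^{r+1}(q!)^2}{r\,(q-r)!\,(q+r)!}.$$

Then $1\le\|c\|_1\le2(1+\ln q)$, and a smooth real function $f$ satisfies

$$\Big|f'(0)-\frac1h\sum_rc_rf(rh)\Big|\le\frac{(q!)^2h^{2q}}{(2q+1)!}\sup|f^{(2q+1)}|\le4^{-q}h^{2q}\sup|f^{(2q+1)}|.$$

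Taking real parts of inner products extends this to functions with values in a Hilbert space.

**Fact 3** (Quantum signal processing [23]). Let $P$ be a complex polynomial of degree at most $n$ with $|P|\le1$ on the unit circle. There are single-qubit unitaries $V_0,\dots,V_n$ such that, for all $|\omega|=1$,

$$\langle0|V_n\,\mathrm{diag}(\omega,1)\cdots V_1\,\mathrm{diag}(\omega,1)\,V_0|0\rangle=P(\omega).$$

**Fact 4** (Oblivious amplitude amplification [4]). Let $\mathcal V$ be unitary with ancilla block $\langle0|\mathcal V|0\rangle=B$, and let $\mathcal R=2|0\rangle\langle0|-I$. The corresponding block of $-\mathcal V\mathcal R\mathcal V^\dagger\mathcal R\mathcal V$ is $3B-4BB^\dagger B$.

**Fact 5.** If $\mathcal V$ and $U$ are unitary and $\|\langle0|\mathcal V|0\rangle-U\|\le\delta$, then $\|\mathcal V|0\rangle\psi-|0\rangle U\psi\|\le\sqrt{2\delta}\,\|\psi\|$. This follows by expanding the square.

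## D Convergence Proofs

### D.1 Proof of Lemma 1 (random decomposition)

If index $j$ stops at step $k$, its coefficients sum to $-1-2-\dots-2^{k-1}+2^k=1$. Hence $H=\sum_\ell\Delta_\ell$ almost surely.

Since $\theta_{\ell_j}\le\max\{\theta_1,2\lambda_j\}$, we have

$$\sum_j\theta_{\ell_j}^{2/3}\le(1+2^{2/3})\Lambda^{2/3}\le3\Lambda^{2/3}.$$

Index $j$ reaches level $\ell_j+k$ with probability $2^{-k}$. Therefore

$$\mathbb E\sum_\ell m_\ell=2m,\qquad \mathbb E\sum_\ell m_\ell\theta_\ell^{2/3}=\frac{\sum_j\theta_{\ell_j}^{2/3}}{1-2^{-1/3}}\le15\Lambda^{2/3}.$$

By Markov's inequality, each of the bounds $\sum_\ell m_\ell\le12m$ and $\sum_\ell m_\ell\theta_\ell^{2/3}\le90\Lambda^{2/3}$ fails with probability at most $1/6$. Some index reaches a step $k\ge\log_2(6m)$ with probability at most $1/6$.

Suppose that none of these three failures occurs. Then

$$\sum_\ell m_\ell^{3/2}\theta_\ell\le\Big(\sum_\ell m_\ell\theta_\ell^{2/3}\Big)^{3/2}\le900\Lambda.$$

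Also $\lambda_j\le\Lambda$ gives $\ell_j\le2+\frac32\log_2m$, so all levels above $L_0$ are empty. ∎

### D.2 Proof of Lemma 2 (signed sums)

We recover $\Delta$ by differentiating a product formula. For complex $z$, let

$$V(z)=e^{-iz\sigma_nB_n}\cdots e^{-iz\sigma_1B_1},\qquad f(z)=V(z)\phi.$$

Regard $f$ as an entire function with values in the space of random vectors, with norm $\|\cdot\|_{L^2}=(\mathbb E\|\cdot\|^2)^{1/2}$. We have $f'(0)=-i\Delta\phi$.

**Derivative bound.** For a fixed vector $u$,

$$\mathbb E_{\sigma_j}\|e^{-iz\sigma_jB_j}u\|^2=\langle u,\cosh(2\,\mathrm{Im}z\,B_j)u\rangle\le e^{2(\mathrm{Im}z)^2\theta^2}\|u\|^2.$$

Put $s=\theta\sqrt n$. Conditioning on the earlier signs, one factor at a time, gives $\|f(z)\|_{L^2}\le e^{(\mathrm{Im}z)^2s^2}$.

Let $k=2q+1$. Cauchy's estimate on a circle of radius $\sqrt k/s$ gives, for real $\xi$,

$$\|f^{(k)}(\xi)\|_{L^2}\le k!\,e^k(s/\sqrt k)^k\le(es\sqrt k)^k.$$

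With $h=1/(es\sqrt k)$, Fact 2 yields

$$\Big\|\Big(\frac ih\sum_rc_rV(rh)-\Delta\Big)\phi\Big\|_{L^2}\le\frac{4^{-q}}h. \tag{4}$$

For real $z$, the adjoint $V(z)^\dagger$ is the same kind of product with the order and the signs reversed. Thus (4) also holds with $-iV(rh)^\dagger$ in place of $iV(rh)$. Averaging the two bounds shows that the Hermitian matrix

$$\tilde\Delta=\frac1{2h}\sum_rc_r\big(iV(rh)-iV(rh)^\dagger\big)$$

satisfies $\|(\tilde\Delta-\Delta)\phi\|_{L^2}\le4^{-q}/h$.

**Encoding.** Store $r+q$ in binary and define the unitary

$$S=\sum_r|r\rangle\langle r|\otimes i\,\mathrm{sign}(c_r)V(rh),$$

taking the sign to be $1$ on unused values of $r$. Let $A$ prepare $|+\rangle\sum_r\sqrt{|c_r|/\|c\|_1}\,|r\rangle$ from $|0\rangle$, and set

$$O=A^\dagger\big(|0\rangle\langle1|\otimes S+|1\rangle\langle0|\otimes S^\dagger\big)A.$$

This is a Hermitian unitary, and $\alpha_\Delta J^\dagger OJ=\tilde\Delta$ for $\alpha_\Delta=\|c\|_1/h$. So we take $\gamma_q=e\sqrt{2q+1}\,\|c\|_1$. The error bound follows from $\|c\|_1\ge1$.

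Each factor $e^{-irh\sigma_jB_j}$ takes one controlled exponential per bit of $r+q$, plus one for the offset $-q$. Extra controls are combined in a work qubit. The preparation $A$ and the signs of the $c_r$ take $\mathrm{poly}(q)$ gates. ∎

### D.3 Proof of Theorem 1 (linear convergence)

**Generating functions.** Write $\hat w_s(z)=\sum_{k\ge0}w_s^kz^k$, and similarly for the other sequences, as formal power series. Fix $s$ and $\ell$, and put $\zeta=z^{n_\ell}$ and $C=-iO_\ell$. Lines 3 and 4, together with the initialization, give

$$\hat y+\hat v=2\sqrt{p_\ell}\,J\hat x,\qquad (2-\zeta)\hat y=\zeta C\hat v.$$

Hence $\hat y=\sqrt{p_\ell}\,(I-M_\ell(z))J\hat x$, where

$$M_\ell(z)=(2-\zeta-\zeta C)(2-\zeta+\zeta C)^{-1}.$$

Line 1 becomes

$$\hat w_s=(I+Y(z))\hat x_s,\qquad Y(z)=\sum_\ell p_\ell J^\dagger M_\ell(z)J.$$

Since $Y(0)=\beta I$, we can define $W(z)=(I-Y(z))(I+Y(z))^{-1}$. Line 2 gives $\hat w_{s+1}=zR_sW(z)\hat w_s$. Therefore

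$$\hat w_{K+1}(z)=\frac{F(z)\psi}{1-z},\qquad F(z)=z^KR_KW(z)\cdots R_1W(z). \tag{5}$$

From $O_\ell^2=I$ we get $M_\ell(1)=iO_\ell$. Thus $Y(1)=i\eta G$ and $F(1)=U$.

**A bound beyond the unit disc.** Let $|z|\le\rho:=e^{1/(8K)}$. Since $n_\ell\le K$, we have $|\zeta|\le e^{1/8}$ and $\mathrm{Re}\,\zeta-1\le0.134\,n_\ell/K$. The matrix $C$ is normal with eigenvalues $c=\pm i$, and

$$|2-\zeta+c\zeta|^2\ge(2-\sqrt2\,e^{1/8})^2>0.15.$$

So $M_\ell(z)$ is analytic and normal. The real parts of its eigenvalues are

$$\frac{|2-\zeta|^2-|\zeta|^2}{|2-\zeta+c\zeta|^2}=\frac{4(1-\mathrm{Re}\,\zeta)}{|2-\zeta+c\zeta|^2}\ge-\frac{4n_\ell}K.$$

Using $p_\ell n_\ell\le1$, we obtain

$$\mathrm{Re}\langle x,Y(z)x\rangle\ge-\gamma\|x\|^2,\qquad \gamma=4L/K\le\tfrac12.$$

It follows that $\|(I+Y)x\|\ge(1-\gamma)\|x\|$, so $W(z)$ is analytic on the closed disc. Moreover,

$$\|(I-Y)x\|^2\le\|(I+Y)x\|^2+4\gamma\|x\|^2\le\Big(\frac{1+\gamma}{1-\gamma}\Big)^2\|(I+Y)x\|^2.$$

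Thus $\|W(z)\|\le e^{3\gamma}$ and $\|F(z)\|\le e^{1/8+12L}\le e^{13L}$.

By Cauchy's estimate, the Taylor coefficients of $F$ satisfy $\|F_j\|\le e^{13L}\rho^{-j}$. By (5), $w_{K+1}^k=\sum_{j\le k}F_j\psi$. The distance to $F(1)\psi$ is therefore at most $e^{13L}\rho^{-k}\|\psi\|/(\rho-1)$, and $1/(\rho-1)\le8K$. ∎

### D.4 Proof of Lemma 3 (the circuit)

Let $N$ be the least power of two with $8Ke^{13L-3N/(8K)}\le\delta$. We run $4N$ iterations.

**Registers.** Besides the system and the $a$ ancillas, we use a position $s$ and a label. The position is stored modulo a power of two larger than $K+8N+2$, so positions in use never collide. The label is either $\star$ or a triple $(\ell,r,c)$ with $0\le r<n_\ell$ and $c\in\{0,1\}$. We call the two components with given $(s,\ell,r)$ a *cell*.

Prepare

$$\frac1{\sqrt{4N}}\sum_{s=2-4N}^{1}|s,\star\rangle\otimes J\psi.$$

Below we omit the common factor $1/\sqrt{4N}$.

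**Iteration $k$.** Call $\star$ and the labels $(\ell,k\bmod n_\ell,1)$ *active*, and let

$$|\chi_k\rangle=\frac{|\star\rangle+\sum_\ell\sqrt{p_\ell}\,|\ell,k\bmod n_\ell,1\rangle}{\sqrt{1+\beta}}.$$

Perform the following operations.

1. For $1\le s\le K$, apply $2|\chi_k\rangle\langle\chi_k|\otimes JJ^\dagger-I$ on the span of the active labels, and the identity elsewhere.
2. On the label $\star$, apply $R_s$ if $1\le s\le K$. Then increment $s$ on this label, whatever its value.
3. For each $\ell$ with $n_\ell$ dividing $k+1$, apply $-iO_\ell$ on all labels $(\ell,\cdot,1)$. Then project the bit $c$ of the labels $(\ell,\cdot,\cdot)$ onto $|+\rangle$, leaving other labels unchanged.

We claim that the following holds before iteration $k<4N$. The component $(s,\star)$ is $Jw_s^k$ for $1\le s\le K+1$. With $k_0=k-(k\bmod n_\ell)$, the cell $(s,\ell,r)$ holds

$$(y_{s,\ell}^{k_0+r},\,v_{s,\ell}^{k_0+r})\ \text{ if }k_0+r<k,\qquad (y_{s,\ell}^{k_0+r},\,y_{s,\ell}^{k_0+r})\ \text{ otherwise}.$$

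This is true for $k=0$. Operation 1 maps the active components $(Jw,y_\ell)$ to $(J(2x-w),v_\ell)$. Operation 2 performs line 2 and moves the next input into position 1. Operation 3 maps each completed cell $(y,v)$ to two components equal to $(y-iO_\ell v)/2$, which is line 4. The claim follows by induction.

**Output.** After $4N$ iterations, the component $(K+1+r,\star)$ is $Jw_{K+1}^{4N-r}$ for $0\le r<N$. Apply a unitary that maps the uniform superposition of these $N$ basis states to $|0\rangle$. Restoring the common factor, the all-zero component is

$$\frac1{2N}\sum_{r<N}w_{K+1}^{4N-r}=:\tfrac12\tilde U\psi.$$

Theorem 1 gives $\|\tilde U-U\|\le\delta$.

**Removing the projections.** As in [21], replace each projection by an increment of a counter, controlled on the complementary subspace. Take the modulus larger than $4NL$. The component with counter zero is then exactly the projected state. We obtain a unitary with block $\tilde U/2$.

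By Fact 4, three uses of this unitary or its inverse give the block $\frac32\tilde U-\frac12\tilde U\tilde U^\dagger\tilde U$. Its distance from $U$ is at most

$$\tfrac32\delta+\tfrac12\big((1+\delta)^3-1\big)\le5\delta.$$

Fact 5 gives the stated error.

**Cost.** Each of the three runs calls $O_\ell$ at most $4N/n_\ell$ times. The state $\chi_k$ has only $L+1$ non-zero amplitudes, all known classically. Operation 2 selects among $\pi_0$ gates. Everything else is arithmetic, comparison or reflection on $O(a+\log(NL))$ qubits. ∎

### D.5 Proof of Theorem 2 (from resolvents to time evolution)

Set $T=L+\lceil4\alpha t\rceil$, $\eta=t/T$ and $\delta=(\varepsilon/(5T))^2$.

**A bounded polynomial.** Let $f(y)=\exp(-i\tan(\frac14\arcsin y))$. The Taylor coefficients of $\tan$ and $\arcsin$ are non-negative. Hence the absolute values of the coefficients of $f$ sum to at most $e^{\tan(\pi/8)}<2$.

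For even $D\ge2$, let $f_D$ be the Taylor polynomial of degree $D$, and put

$$P(y)=(1-y^D)^2f_D(y).$$

For $y\in[-1,1]$ and $u=y^D$, we have $|f_D(y)-f(y)|\le2u$ and $|f(y)|=1$. Therefore

$$|P(y)|\le(1-u)^2(1+2u)\le1,\qquad |P(y)-f(y)|\le4u.$$

Choose $D=O(\log(1/\delta))$ with $4(\sin1)^D\le\delta$.

**One time step.** Add a qubit to the system and replace each $O_\ell$ by $Z\otimes O_\ell$. Assumption 1 then holds for $Z\otimes G$. On an eigenvector of $G$ with eigenvalue $g$, the corresponding $W$ acts on the new qubit as

$$e^{i\varphi/2}\,\mathrm{diag}(\omega,1),\qquad \omega=e^{-i\varphi},\qquad \varphi=4\arctan(\eta g)\in[-1,1].$$

Note that $f(\sin\varphi)=e^{-i\eta g}$.

The function $\omega^{3D}P(\sin\varphi)$ is a polynomial in $\omega$ of degree at most $6D$, bounded by $1$ on the whole unit circle. Apply Fact 3 with $n=6D$. The scalar factors $e^{i\varphi/2}$ multiply to $\omega^{-3D}$. So the unitary $S=V_{6D}W\cdots V_1WV_0$ has block $P(\sin\varphi)$, which is within $\delta$ of $e^{-i\eta g}$. Fact 5 and telescoping give

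$$\|S^T|0\rangle\psi-|0\rangle e^{-iGt}\psi\|\le T\sqrt{2\delta}\,\|\psi\|,$$

where $S^T$ denotes the $T$-th power.

**The whole evolution.** The unitary $V_0S^TV_0^\dagger$ has the form $R_KW\cdots R_1W$, with $K=6DT\ge8L$ and gates of period $6D$. Implement it by Lemma 3 and undo the conjugation. The total error is at most $\sqrt{10\delta}+T\sqrt{2\delta}\le\varepsilon$.

We have $D=O(\Xi)$, $N=O(K\Xi)$ and $1/n_\ell\le1/K+2p_\ell$. Since $Kp_\ell=6D\alpha_\ell t$, the number of calls to $O_\ell$ is $O(\Xi+\Xi^2\alpha_\ell t)$. The gate count follows from $N=O(\Xi^2(L+\alpha t))$. ∎

### D.6 Proof of Theorem 3 (main upper bound)

Sample Algorithm 2 conditioned on $\mathcal E$. Apply the construction of Lemma 2 to every non-empty level, with a common $q$. Put

$$\alpha_\ell=\gamma_q\theta_\ell\sqrt{m_\ell},\qquad \tilde\Delta_\ell=\alpha_\ell J^\dagger O_\ell J,\qquad G=\sum_\ell\tilde\Delta_\ell,$$

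with $\tilde\Delta_\ell=0$ for empty levels. Every realization of $G$ satisfies Assumption 1 with $L\le L_0$. On $\mathcal E$,

$$\alpha\le\sum_\ell m_\ell\alpha_\ell\le\bar\alpha:=900\gamma_q\Lambda. \tag{6}$$

**Error.** Fix a unit vector $\phi$. The event $\{\alpha_\ell\le\bar\alpha\}$ contains $\mathcal E$ and is determined by the signs below level $\ell$. We apply Lemma 2 conditionally on those signs, under the original distribution. This gives

$$\mathbb E\big[\|(\tilde\Delta_\ell-\Delta_\ell)\phi\|^2\,\big|\,\mathcal E\big]\le2\,\mathbb E\big[\mathbf 1_{\{\alpha_\ell\le\bar\alpha\}}\|(\tilde\Delta_\ell-\Delta_\ell)\phi\|^2\big]\le2\cdot16^{-q}\bar\alpha^2.$$

Now take $\phi=e^{-iHs}\psi$. Fact 1 and Minkowski's inequality yield

$$\big(\mathbb E\big[\|(e^{-iGt}-e^{-iHt})\psi\|^2\,\big|\,\mathcal E\big]\big)^{1/2}\le\sqrt2\,L_0\,4^{-q}\bar\alpha t.$$

Some $q=O(\mathcal L)$ makes this at most $\varepsilon/2$. Simulating $G$ by Theorem 2 with error $\varepsilon/2$ proves the mean-square bound.

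The circuit does not depend on the dimension, so the bound also holds for $H_j\otimes I$. The trace distance between pure states is at most their Euclidean distance. Convexity and discarding the ancillas then give error $\varepsilon$.

**Cost.** We have $\Xi=O(\mathcal L)$. By Lemma 1 and (6), the number of queries is

$$\sum_\ell O(m_\ell\log2q)\,(\Xi+\Xi^2\alpha_\ell t)=O(m\mathcal L^2+\Lambda t\,\mathcal L^3).$$

The gate and ancilla counts follow in the same way from Lemma 2, Theorem 2 and (6). ∎

### D.7 Proof of Corollary 1 (sampling the small terms)

Take the minimizing $\kappa$ in (2). If $\kappa=m$, apply Theorem 3. Otherwise let $\mu=\mu_\kappa$ and $n=\lceil2\mu^2t^2/\varepsilon\rceil$. Replace the terms with $j>\kappa$ by $n$ independent samples, each equal to $\mu H_j/(n\lambda_j)$ with probability $\lambda_j/\mu$. The result is $H'=H+E$, where

$$\mathbb EE=0,\qquad \mathbb EE^2\preceq\nu I,\qquad \nu=\mu^2/n.$$

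For a unit vector $\psi$, let $\phi=e^{-iHt}\psi$ and $u=e^{-iH't}\psi-\phi$. Fact 1 gives $\mathbb E\|u\|^2\le\nu t^2$. Using Fact 1 twice, first with the roles of the two matrices exchanged, we get

$$u=-i\int_0^te^{-iH(t-s)}Ee^{-iHs}\psi\,ds-\int_0^t\!\!\int_0^se^{-iH(t-s)}Ee^{-iH'(s-r)}Ee^{-iHr}\psi\,dr\,ds.$$

The first integral has mean zero. Pair the second integrand with a fixed unit vector and move the left copy of $E$ to that side. By Cauchy–Schwarz, the expectation has modulus at most $\nu$. Hence $\|\mathbb Eu\|\le\nu t^2/2$.

The averaged state differs from $\phi\phi^\dagger$ by $(\mathbb Eu)\phi^\dagger+\phi(\mathbb Eu)^\dagger+\mathbb Euu^\dagger$. The trace distance is thus at most $\nu t^2\le\varepsilon/2$.

The Hamiltonian $H'$ has $\kappa+n$ terms, and its parameter $\Lambda$ is at most $\sqrt2(\Lambda_\kappa+\sqrt n\,\mu)$. Since $\mu t\le\sqrt n$, Theorem 3 with error $\varepsilon/2$ gives the claim. ∎

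### D.8 Proof of Theorem 4 (lower bound)

We first treat groups of terms with a common weight.

**Lemma 4.** *Suppose that there are $2b$ disjoint groups of indices, each with $\sum_j\lambda_j\ge\nu$. Put $\tau=\sqrt b\,\nu t$. If $\varepsilon\le\min\{1/3,\tau^2/5\}$, then $Q^*\ge b(1+\tau)/25$.*

*Proof.* **The instance.** Let $D=\max\{1,\lfloor2\tau/\pi\rfloor\}$ and $\varphi=\min\{\tau,\pi/2\}$. Take the complete $b$-ary tree of depth $D$, and let $n$ be its number of vertices. Colour the edges from each vertex to its children by $1,\dots,b$ if the vertex has even depth, and by $b+1,\dots,2b$ otherwise. Each colour class is a matching. Give each edge between depths $r-1$ and $r$ the weight

$$\frac{\varphi}{t\sqrt b}\sqrt{r(D+1-r)}\le\frac{\varphi D}{t\sqrt b}\le\nu.$$

Assign orthonormal vectors $e_v\in\mathbb C^d$ to the vertices. The root vector is fixed and serves as the input. The others are Haar-random. Let $B_g$ be the weighted adjacency matrix of colour $g$ on these vectors, extended by zero, so that $\|B_g\|\le\nu$. Divide $B_g$ among the indices of group $g$ in proportion to $\lambda_j$, and set all other terms to zero. Every query is then a controlled exponential of a single $B_g$.

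On the span of the uniform superpositions over each depth, $tH$ acts as $\varphi\sum_{i=1}^DX_i$ acts on the symmetric states of $D$ qubits. So the target is $\phi=\sum_va_ve_v$, with deterministic coefficients that are constant on each depth. Under the distribution $|a_v|^2$, the depth is binomial with parameters $D$ and $\sin^2\varphi$.

**What the queries reveal.** Consider an algorithm with $Q$ queries. Fix its classical randomness, and refine its operations into measurements with one Kraus operator per outcome. Its state is a unit vector $\bigoplus_o\psi_o$, indexed by transcripts $o$.

A transcript determines the colours $g_1,g_2,\dots$ that are queried. Let $S_0$ contain only the root. Let $S_i$ be $S_{i-1}$ together with its neighbours along edges of colour $g_i$.

Define a *truncated run*, in which query $i$ uses only those edges of colour $g_i$ that touch $S_{i-1}$. Just before query $i$, its branch vector $\tilde\psi_o$ depends only on the $e_v$ with $v\in S_{i-1}$. Given these vectors, every other $e_v$ is uniform on the unit sphere of a subspace of dimension at least $d-n$. Let $\Pi_o$ project the queried register onto the span of the $e_v$ with $v\notin S_{i-1}$. Then

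$$\mathbb E\sum_o\|\Pi_o\tilde\psi_o\|^2\le\frac n{d-n}. \tag{7}$$

Because a colour class is a matching, the true and truncated queries agree on the kernel of $\Pi_o$. Their results on $\tilde\psi_o$ therefore differ by at most $2\|\Pi_o\tilde\psi_o\|$. Telescoping shows that the final states of the two runs differ by at most $2Q\sqrt{n/(d-n)}$ in root mean square.

Bound (7) also holds for the output register, with $S_Q$ in place of $S_{i-1}$. Let $M$ be the maximum of $\sum_{v\in S_Q}|a_v|^2$ over all sequences of $Q$ colours. Split $\phi$ into its parts inside and outside $S_Q$. The true output $\varrho$ then satisfies

$$\big(\mathbb E\langle\phi,\varrho\phi\rangle\big)^{1/2}\le\sqrt M+(2Q+1)\sqrt{n/(d-n)}.$$

This bound survives averaging over the classical randomness. Error $\varepsilon$ implies $\langle\phi,\varrho\phi\rangle\ge1-\varepsilon$. Taking $Q=Q^*$ and letting $d\to\infty$, we conclude that $M\ge1-\varepsilon$.

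**Counting.** A vertex lies in $S_Q$ only if the colours on its path from the root form a subsequence of $g_1,\dots,g_Q$.

If $\tau\ge\pi/2$, the target is uniform on the $b^D$ leaves. Hence

$$\tfrac23\le M\le\binom QDb^{-D}\le\Big(\frac{eQ}{Db}\Big)^D.$$

This forces $Q>Db/(2e)$. Since $D\ge\max\{1,\tau/\pi\}\ge(1+\tau)/(1+\pi)$, the claim follows.

If $\tau<\pi/2$, then $D=1$. Having $Q\le b/2$ would give

$$M\le1-\tfrac12\sin^2\tau\le1-2\tau^2/\pi^2<1-\varepsilon.$$

So $Q>b/2\ge b(1+\tau)/25$. ∎

**Proof of Theorem 4.** Let $b=25Q^*+1$ and $\kappa=\min\{m,2b\}$. We bound the three terms in (2) for this $\kappa$. The first is at most $2b$.

Suppose that $\kappa<m$. Group the indices by their residues modulo $2b$. Since the $\lambda_j$ are sorted, every group has weight at least $\mu_\kappa/(2b)$. As $Q^*<b/25$, the accuracy condition of Lemma 4 must fail. This means that $\mu_\kappa^2t^2/\varepsilon<20b$. If $\kappa=m$, this term is zero.

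For $1\le r\le\kappa/2$, apply Lemma 4 to the first $2r$ indices as singletons, with $\nu=\lambda_{2r}$. Either $r^{3/2}\lambda_{2r}t\le25Q^*$, or $r\lambda_{2r}^2t^2<5\varepsilon\le5/3$. In both cases $r^{3/2}\lambda_{2r}t\le2b$. Using $\lambda_{2r+1}\le\lambda_{2r}$ and $\lambda_1\le2\lambda_2$, we get

$$(\Lambda_\kappa t)^{2/3}\le(2b)^{2/3}\Big(2+2\sum_{r\le b}\frac1r\Big)\le(2b)^{2/3}(4+2\ln b).$$

Therefore $\Gamma\le22b+2b(4+2\ln b)^{3/2}$, which proves the theorem. ∎

## E Table of Key Notation

| Symbol | Meaning |
|---|---|
| $m$, $\lambda_j$, $\lambda$ | Number of terms, their norm bounds, and the sum of these bounds |
| $\Lambda$, $\Gamma$ | The $\ell_{2/3}$ quasi-norm of $(\lambda_j)$, and the complexity measure (2) |
| $Q^*$ | Optimal number of queries |
| $\Delta_\ell$, $m_\ell$, $\theta_\ell$ | A level, its number of terms, and a bound on their norms |
| $O_\ell$, $\alpha_\ell$, $J$ | Block encoding, its normalization, and the ancilla embedding |
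| $\eta$, $n_\ell$ | Stepsize, and refresh period of level $\ell$ |
| $w_s^k$, $y_{s,\ell}^k$ | Input and memory of stage $s$ at iteration $k$ |
| $W$, $K$ | Cayley transform of $\eta G$, and number of stages |
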